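\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ad}{ad}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\theoremstyle{plain}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\textbf{On minimal two-spheres and the volume of positively pinched manifolds}}
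\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract:} We show that the volume of a closed simply connected manifold with $\Ric\geq\delta>0$ and $\sec\leq 1$ is comparable to $(A_1\cdots A_b)^{-1}$, where $A_1,\dots,A_b$ are the areas of the smallest minimal spheres spanning $\pi_2\otimes\R$. The constants depend only on $\delta$ and the dimension. This extends the injectivity radius estimate of Petrunin--Tuschmann and Fang--Rong to infinite $\pi_2$, where the Klingenberg--Sakai conjecture is now known to fail. We also show that min-max spheres stay small under collapse: a closed non-aspherical $n$-manifold with $|\sec|\leq1$ and diameter at most $D$ contains a minimal sphere of index at most $n-2$ and area at most $C(n,D)$.

\section{Introduction}

\subsection{Background}

Klingenberg \cite{Kl} proved that a closed simply connected manifold of even dimension with $0<\sec\leq1$ has injectivity radius at least $\pi$. In odd dimensions no such bound holds, even for $\delta\leq\sec\leq1$, as the examples of Aloff and Wallach \cite{AW} show. Klingenberg--Sakai \cite{KS} and Yau \cite{Y} proposed that there should be a bound depending on $\delta$ and the topology. Burago--Toponogov \cite{BT} obtained one in dimension three. Petrunin--Tuschmann \cite{PT} and Fang--Rong \cite{FR1} obtained one in all dimensions when $\pi_2$ is finite, using the work of Petrunin--Rong--Tuschmann \cite{PRT}. The version in \cite{PT} needs only $\Ric\geq\delta$ and $\sec\leq1$. Very recently Alattar--Corro--Harvey \cite{ACH} and Ge--Jiang--Qian--Tuschmann \cite{GJQT} disproved the conjecture by collapsing uniformly pinched metrics on $S^2\times S^3$. This leaves the problem of finding what does control the injectivity radius when $\pi_2$ is infinite.

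A second problem concerns the size of minimal surfaces. Sacks and Uhlenbeck \cite{SU} found a minimal two-sphere in every closed manifold that is not aspherical, and Micallef and Moore \cite{MM} bounded its index. These theorems give no geometric bound on the area. Nabutovsky and Rotman \cite{NR} bounded the area of a possibly singular minimal surface in terms of a homological filling function. Wu and Zhu \cite{WZ} estimated that function on four-manifolds with bounded Ricci curvature and diameter and with volume bounded below. The filling function need not stay bounded under collapse (Remark \ref{filling}), so this approach does not remove the volume hypothesis.

In this paper we solve the first problem, and we solve the second under two-sided bounds on the sectional curvature.

\subsection{Main result}

Throughout, manifolds are connected and $n\geq3$. A \emph{minimal sphere} is a nonconstant harmonic map from $S^2$, that is, a branched minimal immersion. Its index is the Morse index of the energy.

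\begin{definition}\label{def A}
Let $M$ be closed with finite fundamental group, and let $b$ be the rank of $\pi_2(M)$. For $\gamma\in\pi_2(M)$, let $a(\gamma)$ be the infimum of the areas of the smooth maps $S^2\to M$ in the class $\gamma$. For $1\leq j\leq b$, let $A_j$ be the least number such that the classes with $a(\gamma)\leq A_j$ span a subspace of $\pi_2(M)\otimes\R$ of dimension at least $j$.
\end{definition}

Each $A_j$ is the area of a minimal sphere that minimizes area in its homotopy class (Lemma \ref{attained}). When $b=0$, the product $A_1\cdots A_b$ and the number $A_b$ are read as $1$.

\begin{theorem}\label{volume theorem}
There is a constant $C=C(n,\delta)$ such that every closed $n$-manifold with $\Ric\geq\delta>0$ and $\sec\leq1$ satisfies
\begin{equation}\label{main inequality}
C^{-1}\leq|\pi_1(M)|\cdot\vol(M)\cdot A_1\cdots A_b\leq C.
\end{equation}
\end{theorem}

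\begin{corollary}\label{inj corollary}
Under the same hypotheses,
$$\inj(M)\geq\frac{c(n,\delta)}{|\pi_1(M)|\cdot A_1\cdots A_b}.$$
Along a sequence of such manifolds, $\inj(M)\to0$ if and only if $|\pi_1(M)|\cdot A_b\to\infty$.
\end{corollary}

Thus least-area spheres must become large when a simply connected positively pinched manifold collapses. Min-max spheres behave in the opposite way.

\begin{theorem}\label{minmax theorem}
There is a constant $L=L(n,D)$ with the following property. Let $M$ be a closed $n$-manifold with $|\sec|\leq1$ and $\diam\leq D$ whose universal cover is not contractible. Then for some $2\leq k\leq n$ there is an $L$-Lipschitz map from the unit sphere $S^k$ to $M$ that is not null-homotopic. Moreover, $M$ contains a minimal sphere of index at most $n-2$ and area at most $16\pi L^2$.
\end{theorem}

\begin{example}
Consider the collapsing metrics on $S^2\times S^3$ from \cite{ACH,GJQT}. By Theorem \ref{volume theorem}, the least area of a homotopically nontrivial sphere is comparable to $1/\vol$, and so tends to infinity. By Theorem \ref{minmax theorem} there are nevertheless minimal spheres of bounded area. These are eventually null-homotopic.
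\end{example}

\subsection{Further discussion}

For $b=0$ and $\pi_1=1$, Corollary \ref{inj corollary} is the estimate of \cite{PT,FR1}. Our proof of that case replaces the gluing theorem of \cite{PRT} by the Bochner formula. For $b>0$, inequality (\ref{main inequality}) is two-sided, so the dependence of the volume on the areas is optimal. The Berger spheres show that $\Ric\geq\delta$ cannot be weakened to $\Ric>0$.

The lower curvature bound in Theorem \ref{minmax theorem} is necessary. There are metrics on $S^3$ with $\diam\leq1$ and $\sec\leq\epsilon$ for every $\epsilon>0$ \cite{BG}, and by Gauss--Bonnet their minimal spheres have area at least $4\pi/\epsilon$. We do not know whether the upper curvature bound is necessary. All our constants come from compactness arguments and are not effective.

We rely on the collapsing theory of Cheeger, Fukaya and Gromov \cite{Fu,CFG}. It was used to compare homotopy groups along a collapsing sequence in \cite{FR2}, and to describe simply connected collapsed manifolds as torus quotients in \cite{PT}. The link between the Euler class of a collapsing torus bundle and small eigenvalues on one-forms is due to Colbois--Courtois \cite{CC}, Lott \cite{Lo} and Jammes \cite{Ja}. In particular, Jammes compares the first eigenvalue with the volume for principal torus bundles collapsing to their base. Proposition \ref{nondegenerate} is an equivariant form of this link. Our contribution is to compare the areas of spheres with one fixed norm along the whole sequence, and to combine this comparison with the Euler class.

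In \S\ref{sec sketch} we recall the structure of collapsed manifolds and outline the method. In \S\ref{sec lift} we lift discs from the limit space with uniform Lipschitz bounds. Theorem \ref{minmax theorem} is proved in \S\ref{sec minmax}. Least-area spheres are estimated in \S\ref{sec area}, and Theorem \ref{volume theorem} is proved in \S\ref{sec volume}.

\section{Sketch of the method}\label{sec sketch}

\subsection{Collapse with bounded curvature and diameter}\label{structure}

Let $(M_i,g_i)$ be closed oriented $n$-manifolds with $|\sec|\leq1$ and $\diam\leq D$, and put $G=SO(n)$. We use the fibration theorem of \cite{Fu} and \cite[\S\S 2--4]{CFG}; see also \cite[Theorem 3.5 and Proposition 3.6]{Ro2}. After passing to a subsequence, there are:
\begin{itemize}
\item metrics $\hat g_i$ on $M_i$, whose oriented orthonormal frame bundles $\pr:F_i\to M_i$ carry their canonical metrics;
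\item a closed Riemannian manifold $Y$ with an isometric right $G$-action;
\item $G$-equivariant smooth fibre bundles $f_i:F_i\to Y$.
\end{itemize}
They have the following properties, with constants $C_j$ independent of $i$.

\vspace{0.5em}
$\mathbf{1}^\circ.$ $\frac12g_i\leq\hat g_i\leq2g_i$, and $|\nabla^j\Rm(\hat g_i)|\leq C_j$ for all $j\geq0$.

\vspace{0.5em}
$\mathbf{2}^\circ.$ $|\nabla^jdf_i|\leq C_j$ for all $j\geq0$, and $|df_i(v)|\geq|v|/C_0$ whenever $v$ is orthogonal to the fibres.

\vspace{0.5em}
$\mathbf{3}^\circ.$ The fibres of $f_i$ are connected and have intrinsic diameter at most $C_0$. The universal cover of each fibre is isometric to a simply connected nilpotent Lie group with a left-invariant metric satisfying $|\sec|\leq C_0$.

\vspace{0.5em}
$\mathbf{4}^\circ.$ If the $M_i$ are simply connected, the fibres of $f_i$ are the orbits of a free isometric action of a torus $T_i$. This action commutes with $G$ and is induced by an isometric action on $(M_i,\hat g_i)$ (see \cite{Ro1,PT}).

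\vspace{0.5em}
If the sequence does not collapse, the fibres are points. By $1^\circ$, the change from $g_i$ to $\hat g_i$ alters lengths, areas and volumes by bounded factors. We use $\hat g_i$ unless we say otherwise.

\subsection{Some notations}

We write $C$ for constants that may depend on the sequence but not on $i$. The notation $x\asymp y$ means $C^{-1}y\leq x\leq Cy$. The vector field generated by a Lie algebra element $X$ is $X^\#$. The Levi-Civita connection form on $F_i$ is $\omega$. By $1^\circ$, the curvature of $F_i$, the form $\omega$ and the fields $X^\#$ for fixed $X\in\fg$ are uniformly bounded, together with all their covariant derivatives.

Let
$$B=(Y\times EG)/G.$$
This space does not depend on $i$. Fix $y_0\in Y$ and put $Z_i=f_i^{-1}(y_0)$. The map $f_i$ induces a fibre bundle
\begin{equation}\label{fibration}
Z_i\longrightarrow(F_i\times EG)/G\longrightarrow B.
\end{equation}
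We identify its total space with $M_i$ by the homotopy equivalence $[p,e]\mapsto\pr(p)$. By $3^\circ$ the closed manifold $Z_i$ is aspherical, so $\pi_1(Z_i)$ is torsion free. Hence
\begin{equation}\label{higher}
\pi_k(M_i)\cong\pi_k(B)\quad\textrm{for }k\geq3,
\end{equation}
and there is an exact sequence
\begin{equation}\label{exact}
0\to\pi_2(M_i)\to\pi_2(B)\xrightarrow{\ \partial_i\ }\pi_1(Z_i)\to\pi_1(M_i)\to\pi_1(B)\to1.
\end{equation}

\subsection{Sketch of the argument}

The argument has three steps. \textbf{First}, a fixed class in $\pi_k(B)$ lifts to a uniformly Lipschitz disc in $M_i$ with boundary in the image of $Z_i$. For $k\geq3$ this disc can be closed up. That gives sweep-outs of bounded energy, and hence min-max spheres of bounded area. \textbf{Second}, for $k=2$ only the classes in $\ker\partial_i$ close up, and this kernel moves with $i$. In the simply connected case we show that least area on the kernel is comparable to a fixed norm on $\pi_2(B)$. So $A_1\cdots A_b$ is comparable to the covolume of $\ker\partial_i$. \textbf{Finally}, $\vol(M_i)$ is comparable to the covolume of the image of $\partial_i$. The product of the two covolumes is the Jacobian of $\partial_i$, and positive Ricci curvature keeps this Jacobian away from zero.

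\section{Lifting discs from the limit space}\label{sec lift}

\subsection{Filling spheres in the fibres}

\begin{lemma}\label{fill}
For $k\geq2$ and $R>0$ there is $R'$, independent of $i$, such that every null-homotopic $R$-Lipschitz map $S^{k-1}\to Z_i$ extends to an $R'$-Lipschitz map $D^k\to Z_i$.
\end{lemma}

\begin{proof}
Lift the map to the nilpotent group $N$ covering $Z_i$, and translate it so that it passes through the identity. Its image then lies in the ball of radius $\pi R$.

For an orthonormal basis $\{e_a\}$ of the Lie algebra, the scalar curvature of $N$ is $-\frac14\sum_{a,c}|[e_a,e_c]|^2$. So the Lie bracket is uniformly bounded. The left-trivialized differential of $\exp$ at $X$ is $(1-e^{-\ad X})/\ad X$. Both this operator and its inverse are polynomials in $\ad X$ with universal coefficients. Thus $\exp$ and its inverse have uniformly bounded differentials where $|X|$ is bounded.

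Decompose the Lie algebra orthogonally into the layers of its lower central series. Along a unit speed curve $\exp X(t)$, the component of $X'(t)$ in each layer is bounded by a polynomial in the components of $X(t)$ in the earlier layers. Induction on the layer shows that $|X|\leq C(R)$ on the ball of radius $\pi R$. The linear cone in exponential coordinates is the required extension.
\end{proof}

\subsection{Construction of the lifts}

Let $\beta\in\pi_k(B)$ with $k\geq2$. Lift a representative $(D^k,\partial D^k)\to(B,[y_0,e_0])$ to $Y\times EG$. This gives maps
\begin{equation}\label{pair}
\varphi:D^k\to Y,\qquad\sigma:S^{k-1}\to G,\qquad\varphi|_{\partial D^k}=y_0\sigma,
\end{equation}
and a map $\varepsilon:D^k\to EG$ with $\varepsilon|_{\partial D^k}=e_0\sigma$. We may take $\varphi$ and $\sigma$ smooth. We fix one such choice for each $\beta$, independently of $i$.

\begin{lemma}\label{lift}
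There are a constant $R=R(\beta)$ and smooth $R$-Lipschitz maps $\Phi_i:D^k\to F_i$ and $\psi_i:S^{k-1}\to Z_i$ such that
$$f_i\circ\Phi_i=\varphi,\qquad\Phi_i|_{\partial D^k}=\psi_i\sigma.$$
The disc $\pr\circ\Phi_i$ comes from a lift of $\beta$ to the total space of (\ref{fibration}), and the boundary of this lift is $\psi_i$.
\end{lemma}

\begin{proof}
Choose a point of $F_i$ over $\varphi(0)$. For $x\in D^k$, lift the path $t\mapsto\varphi(tx)$, $0\leq t\leq1$, from this point, orthogonally to the fibres of $f_i$. Let $\Phi_i(x)$ be the endpoint.

By $2^\circ$, the horizontal lifting operator and its covariant derivative are uniformly bounded. The derivative $J$ of the lifted path with respect to $x$ therefore satisfies
$$|\nabla_tJ|\leq C(1+|J|),\qquad J(0)=0,$$
where $C$ also depends on the $C^2$ norm of $\varphi$. Gronwall's inequality bounds $|d\Phi_i|$.

On $\partial D^k$ put $\psi_i=\Phi_i\sigma^{-1}$. By equivariance and (\ref{pair}), this map takes values in $Z_i$. Its differential is bounded by $|d\Phi_i|+C|d\sigma|$. The lift of $\beta$ is $x\mapsto[\Phi_i(x),\varepsilon(x)]$, which equals $[\psi_i(x),e_0]$ on the boundary.
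\end{proof}

\begin{proposition}\label{essential}
Let $\beta\in\pi_k(B)$ be nonzero. Suppose that $k\geq3$, or that $k=2$ and $\beta$ has finite order. Then there are uniformly Lipschitz maps $S^k\to M_i$ that are not null-homotopic.
\end{proposition}

\begin{proof}
The map $\psi_i$ is null-homotopic in $Z_i$. For $k\geq3$ this holds because $Z_i$ is aspherical, and for $k=2$ because $\pi_1(Z_i)$ is torsion free. Let $\Psi_i:D^k\to Z_i$ be the extension given by Lemma \ref{fill}. The discs $\pr\circ\Phi_i$ and $\pr\circ\Psi_i$ have the same boundary values, so they form a uniformly Lipschitz sphere in $M_i$. The second disc comes from a fibre of (\ref{fibration}). The image of the sphere in $B$ therefore represents $\beta\neq0$.
\end{proof}

\section{Min-max spheres of bounded area}\label{sec minmax}

\subsection{Results about harmonic spheres}

Write $E(u)=\frac12\int|du|^2$. For a harmonic sphere this equals the area.

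\begin{theorem}\label{SUMM}
(\cite{SU,MM}) Let $M$ be closed and $k\geq2$. If some $L$-Lipschitz map $S^k\to M$ is not null-homotopic, then $M$ contains a minimal sphere of index at most $k-2$ and area at most $16\pi L^2$.
\end{theorem}

The area bound is not part of the original statement, so we explain how the proof in \cite{MM} gives it. Approximate the map by a smooth $2L$-Lipschitz map $u$, and consider the sweep-out
$$u_x(y)=u\big(x,\sqrt{1-|x|^2}\,y\big),\qquad x\in D^{k-2},\ y\in S^2.$$
It cannot be deformed into the constant maps relative to $\partial D^{k-2}$. For $\alpha>1$ it lies in the sublevel set
$$\Big\{v:\ \int_{S^2}(1+|dv|^2)^\alpha\leq4\pi(1+8L^2)^\alpha\Big\}.$$
Morse theory, applied to this sublevel set as in \cite{MM}, gives nonconstant critical points of index at most $k-2$. Their Dirichlet energies have upper limit at most $16\pi L^2$ as $\alpha\to1$. The minimal sphere of \cite{MM} is a limit or a bubble of these maps. Neither the energy nor the index increases in the limit.

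\subsection{Proof of Theorem \ref{minmax theorem}}

By Theorem \ref{SUMM}, it is enough to find the Lipschitz map. Passing to the orientation cover at most doubles the diameter, so we may assume that $M$ is oriented. Suppose that there are non-aspherical manifolds $M_i$, satisfying the hypotheses, such that every $i$-Lipschitz map $S^k\to M_i$ with $2\leq k\leq n$ is null-homotopic. Pass to a subsequence as in \S\ref{structure}.

By Proposition \ref{essential}, $\pi_k(B)=0$ for $3\leq k\leq n$, and $\pi_2(B)$ is torsion free. By (\ref{higher}) and (\ref{exact}), the same holds for each $M_i$. The group $P=\pi_2(M_i)$ is nonzero, since otherwise the universal cover $\widetilde M_i$ would be contractible by the Hurewicz theorem.

The map $\widetilde M_i\to K(P,2)$ is $(n+1)$-connected. It is therefore an isomorphism on homology in degrees at most $n$, and it is onto in degree $n+1$. Since $P\otimes\Q\neq0$, the rational homology of $K(P,2)$ is nonzero in every even degree and zero in every odd degree. As $H_{n+1}(\widetilde M_i)=0$, the dimension $n$ is even. Then $H_n(\widetilde M_i;\Q)\neq0$, so $\widetilde M_i$ is compact. It has no odd rational homology, and hence $\chi(M_i)\geq1$.

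The Chern--Gauss--Bonnet formula now gives $\vol(M_i,g_i)\geq c(n)$. By Cheeger's lemma \cite{Ch} and the Cheeger--Gromov compactness theorem, a subsequence is uniformly bi-Lipschitz to a fixed manifold. This manifold has $\pi_2\neq0$, and any smooth essential two-sphere in it contradicts the choice of the $M_i$. \qed

\section{Least-area spheres}\label{sec area}

\begin{lemma}\label{attained}
Each $A_j$ in Definition \ref{def A} is the area of a minimal sphere that minimizes area in its homotopy class.
\end{lemma}

\begin{proof}
We may assume that $M$ is simply connected. Integration of closed two-forms shows that only finitely many classes have $a(\gamma)$ below a given number. Choose $\gamma_1,\dots,\gamma_b$ successively, taking $\gamma_j$ of least area among the classes outside the real span of its predecessors. Then $a(\gamma_j)=A_j$.

By \cite[\S5]{SU} (see also \cite{DK}), $a$ is positive on nonzero classes. Moreover, either $a(\gamma_j)$ is attained by a minimal sphere, or $\gamma_j=\gamma'+\gamma''$ with $\gamma',\gamma''\neq0$ and $a(\gamma_j)=a(\gamma')+a(\gamma'')$. In the second case one summand lies outside the span of the predecessors and has smaller area, which is impossible.
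\end{proof}

From now on the $M_i$ are simply connected and are as in \S\ref{structure}. By (\ref{exact}), $B$ is simply connected. So $H=\pi_2(B)=H_2(B;\Z)$, and this group is finitely generated because $Y$ is a closed $G$-manifold. Fix an inner product on $V=H\otimes\R$ for which the lattice $H/\mathrm{torsion}$ has covolume one.

Let $\ft_i$ be the Lie algebra of $T_i$. For $\xi\in\ft_i$, let $|\xi|$ be the length of $\xi^\#$ along $Z_i$, where it is constant. Then $Z_i$ is isometric to $\ft_i/\Lambda_i$, where $\Lambda_i=\pi_1(Z_i)$. The sequence (\ref{exact}) becomes
\begin{equation}\label{short}
0\to\pi_2(M_i)\to H\xrightarrow{\ \partial_i\ }\Lambda_i\to0.
\end{equation}
We extend $\partial_i$ to a linear surjection $V\to\ft_i$. The dimension $m$ of $\ft_i$ does not depend on $i$. Applying Lemma \ref{lift} to a finite generating set of $H$ gives
\begin{equation}\label{bounded}
\|\partial_i\|\leq C.
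\end{equation}

\subsection{Results about equivariant two-forms}\label{cartan}

We use the Cartan model in degree two \cite{GuS}. A \emph{closed pair} $(\Omega,\mu)$ on $Y$ consists of an invariant closed two-form $\Omega$ and an equivariant map $\mu:Y\to\fg^*$ such that
$$d\langle\mu,X\rangle=-\iota_{X^\#}\Omega\qquad\textrm{for }X\in\fg.$$
The pair is \emph{exact} if $\Omega=d\zeta$ and $\langle\mu,X\rangle=\zeta(X^\#)$ for some invariant one-form $\zeta$. Closed pairs modulo exact pairs form $H^2(B;\R)$.

The pull-back of the class of $(\Omega,\mu)$ to $M_i$ is represented by the closed basic form
\begin{equation}\label{basic}
f_i^*\Omega-d\langle\mu\circ f_i,\omega\rangle.
\end{equation}
The same formula holds for any principal $G$-bundle with a connection and an equivariant map to $Y$. In particular, the period of $(\Omega,\mu)$ on the class described by (\ref{pair}) with $k=2$ is
\begin{equation}\label{period}
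\int_{D^2}\varphi^*\Omega-\int_{\partial D^2}\langle\mu\circ\varphi,\sigma^{-1}d\sigma\rangle.
\end{equation}

\subsection{Comparison of area with a fixed norm}

\begin{proposition}\label{comparison}
For every $\gamma\in\pi_2(M_i)\subset H$ of infinite order, $a(\gamma)\asymp|\gamma|$. The constants are independent of $i$ and of $\gamma$.
\end{proposition}

\begin{proof}
\textbf{$1^\circ$ The lower bound.} Fix closed pairs representing a basis of $H^2(B;\R)$. The corresponding forms (\ref{basic}) are uniformly bounded on $M_i$, because $df_i$, $\omega$ and $d\omega$ are uniformly bounded. Integrating them over a cycle in the class $\gamma$ shows that the cycle has area at least $|\gamma|/C$.

\vspace{0.5em}
\textbf{$2^\circ$ The upper bound.} Fix a finite generating set $S=-S$ of $H$. For $\beta\in S$, Lemma \ref{lift} gives a disc in $M_i$ of area at most $C$. Its boundary is the image of a loop $\psi_i$ in $Z_i=\ft_i/\Lambda_i$, of length at most $C$ and in the class $\partial_i\beta$.

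Since $\diam Z_i\leq C_0$, this loop lifts to a path in a ball of radius $C$ about $0\in\ft_i$. The linear homotopy from that path to the segment $t\mapsto t\,\partial_i\beta$ has area at most $C$, and it descends to a homotopy of loops. Attach its image to the disc. We obtain a disc $D_\beta$ of area at most $C$, bounded by the image of the straight loop through $0$ in the class $\partial_i\beta$.

Now write $\gamma=\beta_1+\dots+\beta_N$ with $\beta_l\in S$ and $N\leq C(1+|\gamma|)$. As $\gamma$ has infinite order, $|\gamma|\geq1/C$, and so $N\leq C|\gamma|$. The vectors $v_l=\partial_i\beta_l$ have length at most $C$, and their sum is zero by (\ref{short}). Steinitz's lemma \cite{GS} says that they can be reordered so that all partial sums have length at most $m\max_l|v_l|$.

The closed polygon in $\ft_i$ with these sides then lies in a ball of radius $C$. The cone over it from $0$ has area at most $CN$. Map the cone to $Z_i$ and then to $M_i$, and attach the discs $D_{\beta_l}$ along the images of its sides. The result is a Lipschitz sphere of area at most $CN$. The cone comes from a fibre of (\ref{fibration}), so the sphere maps to $\gamma$ in $H$. Since $\pi_2(M_i)\to H$ is injective, the sphere represents $\gamma$. Smoothing it gives $a(\gamma)\leq C|\gamma|$.
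\end{proof}

Let $K_i=(H/\mathrm{torsion})\cap\ker\partial_i$. By (\ref{short}), this is the image of $\pi_2(M_i)$ in $V$, and it is a lattice in $\ker\partial_i$. Proposition \ref{comparison} shows that $A_j(M_i)$ is comparable to the $j$-th successive minimum of $K_i$. Minkowski's second theorem gives
\begin{equation}\label{minkowski}
A_1(M_i)\cdots A_b(M_i)\asymp\covol(K_i).
\end{equation}

\section{Volume estimates}\label{sec volume}

\subsection{The volume of the fibres}

\begin{lemma}\label{killing}
For $\xi\in\ft_i$ we have $|\xi^\#|\asymp|\xi|$ on all of $F_i$. For each $j$, the ratio $|\nabla^j\xi^\#|/|\xi|$ is bounded independently of $i$ and $\xi\neq0$. Moreover,
\begin{equation}\label{volume}
\vol(M_i)\asymp\covol(\Lambda_i).
\end{equation}
\end{lemma}

\begin{proof}
Differentiating $df_i(\xi^\#)=0$ gives $df_i(\nabla_v\xi^\#)=-(\nabla_vdf_i)(\xi^\#)$. By $2^\circ$ of \S\ref{structure}, the component of $\nabla_v\xi^\#$ orthogonal to the fibres is at most $C|v||\xi^\#|$. The tensor $\nabla\xi^\#$ is skew-symmetric. Its restriction to a fibre vanishes, because the fibre is a flat torus on which $\xi^\#$ is parallel. Hence $|\nabla\xi^\#|\leq C|\xi^\#|$.

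The diameter of $F_i$ is bounded, so Gronwall's inequality gives $|\xi^\#|\asymp|\xi|$. The higher derivatives are bounded by the Killing identity $\nabla^2\xi^\#=\Rm*\,\xi^\#$.

It follows that every fibre of $f_i$ has volume comparable to $\covol(\Lambda_i)$. The coarea formula and $\vol(F_i)=\vol(G)\vol(M_i)$ give (\ref{volume}).
\end{proof}

Let $J_i$ be the Jacobian of the isomorphism $\partial_i:(\ker\partial_i)^\perp\to\ft_i$, with $J_i=1$ if $m=0$. The orthogonal projection of $H/\mathrm{torsion}$ to $(\ker\partial_i)^\perp$ is a lattice of covolume $1/\covol(K_i)$. By (\ref{short}), $\partial_i$ maps this lattice onto $\Lambda_i$. Thus $\covol(\Lambda_i)\covol(K_i)=J_i$. Combining this with (\ref{minkowski}) and (\ref{volume}), we obtain
\begin{equation}\label{identity}
\vol(M_i)\cdot A_1(M_i)\cdots A_b(M_i)\asymp J_i.
\end{equation}
The number $J_i$ is the product of the $m$ singular values of the adjoint $\partial_i^*:\ft_i\to V$. It is bounded above by (\ref{bounded}). So far we have not used positive Ricci curvature.

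\subsection{Nondegeneracy of the Euler class}

\begin{proposition}\label{nondegenerate}
Suppose that $\Ric(g_i)\geq\delta>0$. Then there is $c>0$ such that $|\partial_i^*\xi|\geq c|\xi|$ for all large $i$ and all $\xi\in\ft_i$.
\end{proposition}

\begin{proof}
Otherwise, along a subsequence, there are unit vectors $\xi_i\in\ft_i$ with
\begin{equation}\label{degenerate}
\langle\xi_i,\partial_i\beta\rangle\to0\qquad\textrm{for every }\beta\in H.
\end{equation}
We use them to build one-forms on $M_i$ that violate the Bochner formula.

\vspace{0.5em}
\textbf{Step 1: the connection forms.} Let $\theta_i$ be the one-form on $F_i$ that vanishes on the orthogonal complement of the fibres and satisfies $\theta_i(\eta^\#)=\langle\xi_i,\eta\rangle$ for all $\eta\in\ft_i$. It is invariant under $T_i$ and under $G$. It is built from the metric duals of the fields $\eta^\#$ and the inverse of their Gram matrix. By Lemma \ref{killing}, it is uniformly bounded with all its derivatives.

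The equations
$$d\theta_i=f_i^*\Omega_i,\qquad\theta_i(X^\#)=\langle\mu_i\circ f_i,X\rangle\quad(X\in\fg)$$
define a closed pair $(\Omega_i,\mu_i)$ on $Y$. By $2^\circ$ of \S\ref{structure}, these pairs are bounded in every $C^j(Y)$. After passing to a subsequence, they converge smoothly to a closed pair $(\Omega,\mu)$.

\vspace{0.5em}
\textbf{Step 2: the limit pair is exact.} Let $\beta\in H$, and take $\Phi_i$ and $\psi_i$ from Lemma \ref{lift}. On $\partial D^2$ we have $\Phi_i=\psi_i\sigma$. Hence, by the $G$-invariance of $\theta_i$,
$$\Phi_i^*\theta_i=\psi_i^*\theta_i+\langle\mu_i\circ\varphi,\sigma^{-1}d\sigma\rangle.$$
By Stokes' theorem, the period (\ref{period}) of $(\Omega_i,\mu_i)$ on $\beta$ equals
$$\int_{\partial D^2}\psi_i^*\theta_i=\langle\xi_i,\partial_i\beta\rangle.$$
So (\ref{degenerate}) shows that all periods of $(\Omega,\mu)$ vanish. As $H=H_2(B;\Z)$, the pair is exact. Choose an invariant one-form $\zeta$ on $Y$ with $\Omega=d\zeta$ and $\langle\mu,X\rangle=\zeta(X^\#)$.

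\vspace{0.5em}
\textbf{Step 3: almost closed forms on $M_i$.} Put $\nu_i=\mu_i-\mu$, and define
$$\alpha_i=\theta_i-f_i^*\zeta-\langle\nu_i\circ f_i,\omega\rangle.$$
This form is $G$-invariant and vanishes on every $X^\#$ with $X\in\fg$. It therefore descends to $M_i$. Since $\Omega_i\to\Omega$ uniformly and $\nu_i\to0$ in $C^1$,
\begin{equation}\label{almost closed}
d\alpha_i=f_i^*(\Omega_i-\Omega)-d\langle\nu_i\circ f_i,\omega\rangle\longrightarrow0\quad\textrm{uniformly}.
\end{equation}
The field $\xi_i^\#$ descends to a Killing field $W_i$ of $(M_i,\hat g_i)$ with $|W_i|\leq C$. Because $df_i(\xi_i^\#)=0$,
\begin{equation}\label{pairing}
\alpha_i(W_i)=1-\langle\nu_i\circ f_i,\omega(\xi_i^\#)\rangle\longrightarrow1\quad\textrm{uniformly}.
\end{equation}

\vspace{0.5em}
\textbf{Step 4: the Bochner formula.} Write $\alpha_i=dh_i+\alpha_i'$, where $\alpha_i'$ is coclosed for the original metric $g_i$. In that metric,
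$$\int|d\alpha_i|^2=\int|\nabla\alpha_i'|^2+\Ric(\alpha_i',\alpha_i')\geq\delta\int|\alpha_i'|^2.$$
Since $g_i$ and $\hat g_i$ are uniformly equivalent, it follows that $\|\alpha_i'\|_{L^2}\leq C\|d\alpha_i\|_{L^2}$ for $\hat g_i$ as well. The field $W_i$ is divergence free for $\hat g_i$. Hence
$$\int_{M_i}\alpha_i(W_i)=\int_{M_i}\alpha_i'(W_i)\leq C\sup|d\alpha_i|\cdot\vol(M_i).$$
After dividing by $\vol(M_i)$, the left side tends to $1$ by (\ref{pairing}), and the right side tends to $0$ by (\ref{almost closed}). This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{volume theorem} and Corollary \ref{inj corollary}}

The universal cover of $M$ is closed, has volume $|\pi_1(M)|\vol(M)$, and has the same numbers $A_j$. So it is enough to prove (\ref{main inequality}) for simply connected manifolds. The hypotheses give $\sec\geq-(n-2)$, and Myers' theorem bounds the diameter. After a fixed rescaling, \S\ref{structure} applies.

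If the theorem failed, there would be a sequence along which $\vol(M_i)A_1\cdots A_b$ tends to $0$ or to $\infty$. Pass to a subsequence as in \S\ref{structure}. By (\ref{bounded}) and Proposition \ref{nondegenerate}, all $m$ singular values of $\partial_i^*$ lie between two positive constants for large $i$. So $J_i\asymp1$, and this contradicts (\ref{identity}). The theorem is proved.

For the corollary, Cheeger's lemma \cite{Ch} and volume comparison give
$$c\vol(M)\leq\inj(M)\leq C\vol(M)^{1/n},$$
with constants depending only on $n$ and $\delta$. Together with (\ref{main inequality}), this proves the lower bound for $\inj(M)$. It also shows that $\inj(M)\to0$ exactly when $|\pi_1(M)|A_1\cdots A_b\to\infty$. By Lemma \ref{attained} and the Gauss--Bonnet formula, $A_j\geq4\pi$, so $A_b\leq A_1\cdots A_b\leq A_b^{\,b}$. Finally $b\leq C(n,\delta)$, by Gromov's Betti number theorem \cite{Gr} applied to the universal cover. This gives the last assertion. \qed

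\begin{remark}
The upper bound in (\ref{main inequality}) uses only (\ref{bounded}) and (\ref{identity}). It therefore holds for every closed simply connected manifold with $|\sec|\leq1$ and $\diam\leq D$, with $C=C(n,D)$.
\end{remark}

\begin{remark}\label{filling}
Suppose that every loop of length at most $3\diam(M)$ bounds an integral two-chain of mass at most $F$. Triangulate a two-cycle finely and join its vertices to a base point. Filling the resulting loops shows that $H_2(M;\Z)$ is generated by cycles of mass at most $3F+1$. The lower bound in Proposition \ref{comparison} holds for all cycles. By Corollary \ref{inj corollary}, $F$ must therefore tend to infinity along every collapsing sequence of simply connected manifolds with $\Ric\geq\delta$ and $\sec\leq1$. On such sequences the bounds of \cite{NR} degenerate, while that of Theorem \ref{minmax theorem} does not.
\end{remark}

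\end{document}
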